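\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb, times}
\usepackage{hyperref}

\DeclareMathOperator{\Int}{Int}
\newcommand{\Mxi}{(M,\xi)}
\newcommand{\disk}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title{Symplectic caps and retracts of closed symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every weak symplectic filling of a contact manifold of dimension at least five embeds in a closed symplectic manifold, as Eliashberg and Etnyre proved in dimension three. The closed manifold may be chosen to retract onto the filling, and to be symplectically aspherical whenever the filling is. These results follow from a theorem on the topology of caps: a map from a contact manifold of dimension at least five to a space extends over some symplectic cap if and only if it bounds in complex bordism. Another consequence is that an integral homology class of even degree at least six is carried by a closed symplectic manifold exactly when it is carried by a stably complex one. In particular, every closed almost complex manifold of dimension at least six receives a degree one map from a closed symplectic manifold.

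The caps are assembled from Liouville connect sums along the fibers of Lefschetz fibrations. These sums realize commutators of symplectomorphisms, and we show that in every dimension a power of a Dehn twist becomes a product of commutators once the fiber is suitably enlarged.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Preliminaries}

Our contact manifolds $\Mxi$ are closed, non-empty and cooriented, but need not be connected. They have dimension $2n+1$ and are oriented by $\alpha\wedge(d\alpha)^{n}$, where $\alpha$ is a contact form.

Let $(W,\omega)$ be a compact symplectic manifold, and let $\Mxi$ be a contact manifold formed by some components of $\partial W$. We call $M$ \emph{convex} (resp.\ \emph{concave}) if near $M$ the form $\omega$ has a primitive which restricts to a contact form for $\xi$ and whose Liouville vector field points outward (resp.\ inward). If $M=\partial W$, then $W$ is called a \emph{strong filling} in the convex case and a \emph{cap} in the concave case. The following weaker notion is due, in high dimensions, to Massot, Niederkr\"{u}ger and Wendl \cite{MNW}.

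\begin{defn}\label{Def:Weak}
We say that $M$ is \emph{weakly convex} if, with $M$ oriented as part of $\partial W$,
\begin{equation*}
\alpha\wedge\big(\omega|_{TM}+t\,d\alpha\big)^{n}>0
\end{equation*}
for all $t\geq 0$ and all contact forms $\alpha$ for $\xi$. If also $M=\partial W$, then $(W,\omega)$ is a \emph{weak filling} of $\Mxi$.
\end{defn}

Every contact $3$-manifold has a cap \cite{EH}. Eliashberg \cite{El04} and Etnyre \cite{Et} proved the stronger statement that every $4$-dimensional weak filling embeds in a closed symplectic manifold. This is a key step in the proof of Property P \cite{KM}. In higher dimensions, caps were constructed for Stein fillable manifolds by Lisca and Mati\'{c} \cite{LM}, and for all contact manifolds by Conway and Etnyre \cite{CoE} and by Lazarev \cite{La}. So strong fillings can always be closed up. To our knowledge, the question for weak fillings has remained open in every dimension above four.

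The difficulty is that the class $[\omega|_{TM}]\in H^{2}(M;\R)$ has to extend over the cap. In dimension three this class can be killed by Legendrian surgery. That is impossible when $n\geq 2$: a Weinstein cobordism is built on its convex end using handles of index at least $n+1$, so a non-zero class of degree two on the cobordism is still non-zero on that end. We are thus led to ask how much of the topology of $M$ can be made to survive in a cap.

\subsection{Caps over a space}

A contact structure makes $M$ stably complex, through the isomorphism $TM\oplus\R\cong\xi\oplus\C$. Hence a map $f:M\rightarrow X$ defines a complex bordism class
\begin{equation*}
[M,\xi,f]\in\Omega^{U}_{2n+1}(X).
\end{equation*}
This class vanishes if $f$ extends over a cap, because caps are almost complex. Our main result is the converse. It comes with some control of the symplectic form, for which we use the following term.

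\begin{defn}\label{Def:TorusExact}
Let $(Z,\omega)$ be a compact symplectic manifold. Let $A\subset Z$ be a compact codimension zero submanifold on which $\omega$ has a given primitive $\lambda_{A}$. We say that $\omega$ is \emph{torus-exact relative to $A$} if
\begin{equation*}
\omega=d\lambda+g^{*}\sigma,
\end{equation*}
where $\lambda$ extends $\lambda_{A}$, $g$ is a smooth map from $Z$ to a torus which is constant near $A$, and $\sigma$ is a closed $2$-form on the torus. A cap is \emph{torus-exact} if this holds relative to a collar of its boundary, with its Liouville form.
\end{defn}

A torus-exact form vanishes on $\pi_{2}(Z)$. In other words, it is \emph{symplectically aspherical}.

\begin{thm}\label{Thm:Caps}
Let $\Mxi$ be a contact manifold of dimension $2n+1\geq 5$, and let $f:M\rightarrow X$ be a map to a path connected space. Then $f$ extends over some cap of $\Mxi$ if and only if $[M,\xi,f]=0$ in $\Omega^{U}_{2n+1}(X)$. In that case the cap may be chosen connected and torus-exact.
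\end{thm}

The case where $X$ is a point is the existence theorem of \cite{CoE, La}. Theorem \ref{Thm:Caps} will be deduced from the following statement, which holds in all dimensions.

\begin{thm}\label{Thm:Retract}
Every connected Weinstein domain $(W,\lambda)$ embeds symplectically in a closed connected symplectic manifold $(Z,\omega)$ of the same dimension, in such a way that
\begin{enumerate}
\item there is a continuous retraction $Z\rightarrow W$, and
\item $\omega$ is torus-exact relative to $(W,\lambda)$.
\end{enumerate}
\end{thm}

The embeddings of \cite{LM} have projective targets. These cannot in general retract onto $W$, for reasons already visible in the rational homotopy type: a retract of a formal space is formal.

\subsection{Outline of the main construction}

Our tool is Avdek's \emph{Liouville connect sum} \cite{Av}. Given two disjoint embeddings of a Liouville domain $\Sigma$ as a hypersurface in a contact manifold, one attaches a symplectic handle modeled on $\Sigma\times[-1,1]^{2}$. The result depends on the embeddings, and one of them may be precomposed with any symplectomorphism of $\Sigma$. In \cite[\S 8]{Av} such handles are attached along pages of open books in order to compose monodromies and to build contact manifolds fibered over the circle.

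We use two interlaced handles of this kind to multiply the monodromy of a Lefschetz fibration by an arbitrary commutator, at the price of adding genus to the base. Dehn twists can only be inserted with one sign, but commutators can be inserted with either. Moreover, the new handles do not kill any homotopy class of the fiber on which the inserted maps have no effect.

To prove Theorem \ref{Thm:Retract}, we present $W$ as a Lefschetz fibration over the disk. We enlarge the fiber so that, for each vanishing cycle $V$, a power of the Dehn twist $\tau_{V}$ is a product of commutators supported in a region that maps null-homotopically to $W$. Further copies of $\tau_{V}$ and Liouville connect sums then cancel the monodromy. The base can now be closed up, and the fiber is closed up by induction on the dimension.

In dimension four, the use of commutators to produce Lefschetz fibrations over closed surfaces is well established \cite{KO, EKKOS}. It rests on the lantern relation. Stein domains fibered over surfaces of positive genus are studied in \cite{BVHM, LVW} and, in high dimensions, in \cite{Ka, Zh}. Our substitute for the lantern relation is not explicit. It is obtained by applying the Giroux correspondence of Breen, Honda and Huang \cite{BHH} to two of Lazarev's fillings of one contact sphere \cite{La}. We cite \cite{BHH} as a preprint, and state what we use from it in Theorem \ref{Thm:BHH}.

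\subsection{Applications}\label{Sec:IntroApplications}

Proofs of the following results are given in Section \ref{Sec:Applications}.

\subsubsection{Weak fillings}

\begin{thm}\label{Thm:Weak}
Let $(W,\omega)$ be a compact connected symplectic manifold of dimension at least six.
\begin{enumerate}
\item If $M\subset\partial W$ is weakly convex, then $(W,\omega)$ embeds in a compact symplectic manifold of the same dimension whose boundary is $\partial W\setminus M$.
\item If $(W,\omega)$ is a weak filling, then it embeds in a closed connected symplectic manifold of the same dimension which retracts onto $W$. If $\omega$ vanishes on $\pi_{2}(W)$, the closed manifold may be chosen symplectically aspherical.
\end{enumerate}
\end{thm}

Together with \cite{El04, Et}, this shows that weak fillings can be closed up in all dimensions. Capping all boundary components but one gives the following.

\begin{cor}\label{Cor:Semifilling}
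Each component of a weakly fillable contact manifold of dimension at least five is weakly fillable.
\end{cor}

\subsubsection{Symplectic domination}

Fine and Panov \cite{FP} proved that every closed oriented manifold of even dimension receives a map of positive degree from a closed symplectic manifold. Their symplectic manifold is a multisection of a twistor space, and the degree is not controlled. See \cite{ACS} for an odd-dimensional analogue. We determine which degrees occur. Say that a closed oriented manifold $Z$ \emph{carries} $x\in H_{*}(X;\Z)$ if some map $Z\rightarrow X$ sends $[Z]$ to $x$.

\begin{thm}\label{Thm:Steenrod}
Let $X$ be path connected, and let $x\in H_{2n+2}(X;\Z)$ with $n\geq 2$. The following are equivalent:
\begin{enumerate}
\item $x$ is carried by a closed stably complex manifold.
\item $x$ is carried by a closed symplectic manifold.
\item $x$ is carried by a closed, connected, symplectically aspherical manifold.
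\end{enumerate}
\end{thm}

\begin{cor}\label{Cor:Domination}
Let $X$ be a closed connected oriented manifold of even dimension at least six. Then $X$ receives a map from a closed connected symplectically aspherical manifold whose degree is positive and depends only on $\dim X$. If $X$ is stably complex, or if $H_{*}(X;\Z)$ is torsion-free, there is such a map of degree one.
\end{cor}

Degree one is not always possible. See Remark \ref{Rmk:Spinc}.

\subsubsection{Weakly exact Lagrangians}

\begin{cor}\label{Cor:Lagrangian}
Every closed connected manifold $Q$ of positive dimension is a Lagrangian submanifold of a closed symplectic manifold $(Z,\omega)$ such that $Z$ retracts onto $Q$ and $\omega$ vanishes on $\pi_{2}(Z,Q)$.
\end{cor}

\subsection{Outline}

The paper is arranged as follows.

\textbf{Section \ref{Sec:Definitions}.} We fix notation and state the results which we quote.

\textbf{Section \ref{Sec:Commutators}.} A power of a Dehn twist is expressed as a product of commutators.

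\textbf{Section \ref{Sec:Sums}.} Liouville connect sums turn such an expression into a Lefschetz fibration which is trivial along its boundary.

\textbf{Section \ref{Sec:Closing}.} We prove Theorem \ref{Thm:Retract}.

\textbf{Section \ref{Sec:Caps}.} We pass from Weinstein domains to arbitrary contact manifolds, proving Theorem \ref{Thm:Caps}.

\textbf{Section \ref{Sec:Applications}.} The applications are proved.

\section{Notation and definitions}\label{Sec:Definitions}

We follow \cite{CE} for Liouville and Weinstein domains and cobordisms. A Liouville homotopy of domains induces an exact symplectomorphism of their completions which respects the Liouville forms outside a compact set. We use it without comment to transport compact Lagrangians and compactly supported symplectomorphisms, enlarging a domain inside its completion when necessary.

\subsection{Symplectic mapping classes}

Let $(\Sigma,\beta)$ be a Liouville domain of dimension $2n$, and let $U\subset\Int(\Sigma)$ be open. We write $\Gamma(U)$ for the group of isotopy classes of compactly supported symplectomorphisms of $U$. Such a symplectomorphism $\phi$ is \emph{exact} if $\phi^{*}\beta-\beta=dh$ with $h$ compactly supported in $U$.

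\begin{lemma}\label{Lemma:Exact}
Every class in $\Gamma(U)$ has an exact representative. An exact representative of the trivial class is generated by a Hamiltonian compactly supported in $U$.
\end{lemma}

\begin{proof}
Given $\phi$, let $\psi_{t}$ be the flow of the vector field which is $d\beta$-dual to $\phi^{*}\beta-\beta$. It is symplectic and compactly supported in $U$. The computation in \cite[Lemma 3.3]{Av} shows that $\psi_{1}^{*}\beta-\phi^{*}\beta$ has a compactly supported primitive, so $\phi\psi_{1}^{-1}$ is exact. This correction depends smoothly on $\phi$, and $\psi_{t}$ is Hamiltonian if $\phi$ is already exact. Applying it to a path from the identity to an exact map, we obtain a path of exact maps with the same ends. Such a path is Hamiltonian.
\end{proof}

All Lagrangian spheres are taken to be \emph{framed}, that is, identified with $S^{n}$ up to isotopy and the action of $O(n+1)$. A Lagrangian sphere $V\subset U$ has a Dehn twist $\tau_{V}\in\Gamma(U)$. If $V,S\subset U$ meet transversely in a single point, then
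\begin{equation}\label{Eq:Braid}
\tau_{V}\tau_{S}\tau_{V}=\tau_{S}\tau_{V}\tau_{S},
\end{equation}
so $\tau_{V}$ and $\tau_{S}$ are conjugate. See \cite[Appendix A]{Se99} and \cite[\S 16]{Se08}. The framings play no role here, since they can be isotoped to be standard near the intersection point.

\subsection{Dual disks}\label{Sec:Dual}

\begin{defn}
Let $V\subset\Int(\Sigma)$ be a Lagrangian sphere. A \emph{dual disk} for $V$ is a properly embedded Lagrangian disk $D\subset\Sigma$ which is tangent to the Liouville vector field near $\partial D$ and meets $V$ transversely in exactly one point.
\end{defn}

The boundary of a dual disk is Legendrian. By general position, it can be moved off any given isotropic submanifold of $\partial\Sigma$ by changing $D$ slightly near $\partial\Sigma$. So finitely many dual disks may be assumed to have disjoint boundaries, and dual disks persist when Weinstein handles are attached to $\Sigma$. They also persist under Liouville homotopies and compactly supported symplectomorphisms.

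A Lagrangian sphere $V$ in a Weinstein domain is \emph{regular} \cite{EGL} if, up to Weinstein homotopy, the domain is obtained from $\disk^{*}V$ by attaching Weinstein handles. A cotangent fiber then gives a dual disk.

\subsection{Exact Lefschetz fibrations}\label{Sec:Lefschetz}

We use the set-up of \cite[\S 1]{Se03}. An \emph{exact Lefschetz fibration} with fiber $(\Sigma,\beta)$ is a map $\pi:E\rightarrow F$ to a compact oriented surface, together with a $1$-form $\Theta$ on $E$. The form $d\Theta$ is symplectic on the smooth part of each fiber. Near each critical point there are complex coordinates in which $\pi=\sum z_{j}^{2}$ and $d\Theta$ is K\"{a}hler. Near the boundaries of the fibers, $E$ is a product and $\Theta=\beta$.

We say that $E$ is \emph{supported in $U$} if, for some compact $N\subset U$, this product region extends to $(\Sigma\setminus N)\times F$, still with $\Theta=\beta$. It is \emph{trivial over} a subset of $F$ if, over a neighborhood of that subset, the product region extends to all of $\Sigma$. We need three standard facts.

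\begin{enumerate}
\item[(L1)] For each exact Lagrangian sphere $V\subset\Sigma$ there is an \emph{elementary} fibration over the disk with one critical point, vanishing cycle $V$ and monodromy $\tau_{V}$. It may be supported in any neighborhood of $V$. See \cite[\S 1]{Se03}.
\item[(L2)] Suppose that $F$ is a disk with Liouville form $\lambda_{F}$, and that $E$ has vanishing cycles $V_{1},\dots,V_{k}$. For large $K$, the form $\Theta+K\pi^{*}\lambda_{F}$ makes $E$ a Liouville domain after rounding corners. Up to homotopy, this domain is obtained from $\Sigma\times\disk^{2}$ by attaching critical Weinstein handles along the $V_{i}$. We call it the \emph{total space} of $(\Sigma;V_{1},\dots,V_{k})$. It deformation retracts onto the union of a fiber and the $k$ thimbles. Its boundary is supported by the open book with page $\Sigma$ and monodromy $\tau_{V_{1}}\cdots\tau_{V_{k}}$. See \cite[\S 6]{GP} and \cite[\S 16]{Se08}.
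\item[(L3)] Let $\pi:Z\rightarrow B$ be a Lefschetz fibration of closed manifolds, and let $\omega_{B}$ be an area form on $B$. Suppose that a closed $2$-form $\Omega$ is symplectic on the smooth part of each fiber and K\"{a}hler in the local models at the critical points. Then $\Omega+K\pi^{*}\omega_{B}$ is symplectic for large $K$. This is the argument of Thurston and Gompf; see \cite{Go} and \cite[\S 1]{Se03}.
\end{enumerate}

\subsection{Three results from the literature}

\begin{thm}[Eliashberg \cite{El90}, {\cite[Theorem 13.1]{CE}}]\label{Thm:Eliashberg}
Let $N$ be a compact almost complex cobordism of dimension $2n+2\geq 6$, built on its possibly empty negative end with handles of index at most $n+1$. Suppose that the almost contact structure on the negative end comes from a contact structure $\xi$. Then $N$ has a Weinstein structure which induces $\xi$ on the negative end and is homotopic, relative to that end, to the given almost complex structure.
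\end{thm}

\begin{thm}[Lazarev {\cite[Theorems 1.1 and 1.8, Corollary 1.11]{La}}]\label{Thm:Lazarev}
Let $n\geq 2$.
\begin{enumerate}
\item Let $\xi_{1},\xi_{2}$ be contact structures on a closed connected $(2n+1)$-manifold $Y$ which are homotopic as almost contact structures. Then there are Weinstein cobordisms $T_{1},T_{2}$, diffeomorphic to $[0,1]\times Y$ and with concave ends $(Y,\xi_{1})$ and $(Y,\xi_{2})$, whose convex ends are contactomorphic by a map homotopic to the identity of $Y$.
\item Some contact structure on $S^{2n+1}$ has two Weinstein fillings which are not homotopy equivalent.
\end{enumerate}
\end{thm}

The last clause of (1) comes from the construction in \cite{La}. There one starts with product cobordisms from a single overtwisted structure on $Y$ to $\xi_{1}$ and to $\xi_{2}$. The $T_{i}$ extend these to two cobordisms which are Weinstein homotopic relative to their common concave end. The contactomorphism is therefore pseudo-isotopic to the identity.

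Recall that a \emph{positive stabilization} of an open book attaches a critical Weinstein handle to the page along the boundary of a Lagrangian disk. The monodromy is composed with the Dehn twist along the resulting Lagrangian sphere.

\begin{thm}[Giroux--Pardon \cite{GP}, Breen--Honda--Huang \cite{BHH}]\label{Thm:BHH}
Let $n\geq 1$.
\begin{enumerate}
\item Every Weinstein domain of dimension $2n+2$ is Weinstein homotopic to the total space of some $(\Sigma;V_{1},\dots,V_{k})$, where $\Sigma$ is a Weinstein domain and the $V_{i}$ are exact, regular Lagrangian spheres.
\item If two such total spaces have contactomorphic boundaries, then their open books have a common positive stabilization. That is, after finitely many positive stabilizations of each, the pages become deformation equivalent, by an equivalence which conjugates one monodromy to the other up to compactly supported symplectic isotopy.
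\end{enumerate}
\end{thm}

Part (1) was proved in \cite{GP}, and reproved in \cite{BHH} with regular vanishing cycles. Regularity will be used only to provide dual disks. When $n=1$ these exist in any case, since an exact circle in a surface is homologically non-trivial. Part (2) is the Giroux correspondence for the strongly Weinstein open books of \cite{BHH}, which include the open books arising in (1). We use it only for $n\geq 2$.

\section{Dehn twists and commutators}\label{Sec:Commutators}

We first show that Dehn twists become conjugate after a controlled enlargement of the domain.

\begin{lemma}\label{Lemma:Join}
Let $\Sigma$ be a possibly disconnected Weinstein domain of dimension $2n\geq 2$. Let $V,V'\subset\Sigma$ be Lagrangian spheres with dual disks $D,D'$ such that $V\cup D$ is disjoint from $V'\cup D'$. One can attach a Weinstein $1$-handle and a Weinstein $n$-handle, meeting $\partial\Sigma$ in an arbitrarily small neighborhood of $\partial D\cup\partial D'$, so that the following holds. The twists $\tau_{V}$ and $\tau_{V'}$ are conjugate in $\Gamma(U)$ for every open set $U$ containing $V$, $V'$ and a certain Lagrangian sphere $S$, which lies in the union of $D$, $D'$ and the two handles.
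\end{lemma}

\begin{proof}
Attach the $1$-handle at a point of $\partial D$ and a point of $\partial D'$. Frame it so that the standard Lagrangian strip $\disk^{1}\times\disk^{n-1}$ in the handle joins $D$ to $D'$. This gives a Lagrangian disk $D\natural D'$ with Legendrian boundary. Attach the $n$-handle along this boundary, using a parameterization which extends over the disk. The union $S$ of $D\natural D'$ and the core is a Lagrangian sphere. It meets each of $V$ and $V'$ transversely in one point. Now apply Equation \eqref{Eq:Braid} twice.
\end{proof}

Several of these operations can be carried out at once if the boundaries of all the disks involved are disjoint.

\begin{prop}\label{Prop:Commutators}
For every $n\geq 1$ there exist a connected Weinstein domain $P$ of dimension $2n$, a Lagrangian sphere $V_{P}\subset P$ with a dual disk, and an integer $d\geq 1$, such that $\tau_{V_{P}}^{d}$ is a product of commutators in $\Gamma(\Int(P))$.
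\end{prop}

\begin{proof}
For $n=1$, let $P$ have genus three and one boundary component, and let $V_{P}$ be non-separating. By Moser's argument $\Gamma(\Int(P))$ is the mapping class group. This group contains a lantern relation among seven non-separating curves, whose twists are all conjugate. So we may take $d=1$.

Now let $n\geq 2$, and let $W_{1},W_{2}$ be the two fillings of Theorem \ref{Thm:Lazarev}(2). A Weinstein filling of a contact $(2n+1)$-sphere is $n$-connected and has the homotopy type of an $(n+1)$-dimensional complex. It is therefore a wedge of $(n+1)$-spheres. Since $W_{1}$ and $W_{2}$ are not homotopy equivalent,
\begin{equation*}
\chi(W_{1})\neq\chi(W_{2}).
\end{equation*}

Present each $W_{j}$ as in Theorem \ref{Thm:BHH}(1). If a presentation has fiber $\Sigma$ and $k$ vanishing cycles, then
\begin{equation}\label{Eq:Euler}
\chi(W_{j})=\chi(\Sigma)+(-1)^{n+1}k.
\end{equation}
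A positive stabilization adds $(-1)^{n}$ to $\chi(\Sigma)$ and adds one twist to the monodromy, so it preserves Equation \eqref{Eq:Euler}. The new twist is along a sphere with a dual disk, namely the cocore of the new handle. By Section \ref{Sec:Dual}, the old spheres keep their dual disks.

Theorem \ref{Thm:BHH}(2) thus provides a connected Weinstein domain $P_{0}$ and a relation
\begin{equation}\label{Eq:Relation}
\tau_{A_{1}}\cdots\tau_{A_{a}}=\tau_{B_{1}}\cdots\tau_{B_{b}}\quad\text{in}\quad\Gamma(\Int(P_{0})),
\end{equation}
in which every sphere has a dual disk. Here any conjugation has been absorbed into the spheres $B_{j}$. By Equation \eqref{Eq:Euler} we have $a\neq b$.

Let $V_{P}$ be the zero section of a separate copy of $\disk^{*}S^{n}$, and choose $a+b+1$ distinct cotangent fibers. Apply Lemma \ref{Lemma:Join} to $P_{0}\sqcup\disk^{*}S^{n}$, joining each $A_{i}$ and each $B_{j}$ to $V_{P}$ through its own fiber. Call the result $P$. The unused fiber is a dual disk for $V_{P}$. All the twists in Equation \eqref{Eq:Relation} are conjugate to $\tau_{V_{P}}$ in $\Gamma(\Int(P))$. So $\tau_{V_{P}}^{d}$ is trivial in the abelianization for $d=|a-b|$.
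\end{proof}

\section{Liouville connect sums of Lefschetz fibrations}\label{Sec:Sums}

Fix a Liouville domain $(\Sigma,\beta)$ and an open set $U\subset\Int(\Sigma)$. In this section all fibrations are exact, have fiber $\Sigma$, and are supported in $U$.

\subsection{Trivializing along the boundary}\label{Sec:Trivializing}

Let $I$ be an interval or a circle in $\partial F$. Suppose that over a neighborhood of $I$ we have identified the fibers of $E$ with $\Sigma$ by exact symplectomorphisms, extending the given product structure outside a compact subset of $U$. In this identification
\begin{equation*}
\Theta=\beta+dH+\kappa,
\end{equation*}
where $H$ is a function and $\kappa$ is a $1$-form vanishing on vertical vectors. Both are supported over a compact subset of $U$.

Replace $\Theta$ by $\beta+d(\chi H)+\chi\kappa$, where $\chi$ is a function on the base which vanishes near $I$ and equals $1$ outside a slightly larger neighborhood. This does not change the symplectic forms on the fibers, and it makes $E$ trivial over $I$.

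When $I$ is an interval, parallel transport supplies the required identification. When $I$ is a circle, it does so provided that the monodromy is trivial in $\Gamma(U)$. Indeed, by Lemma \ref{Lemma:Exact} we can then correct the parallel transport by a Hamiltonian isotopy. The correction can be made away from any given interval over which $E$ is already trivial.

\subsection{Twisted handles}\label{Sec:Handles}

Suppose that $E$ is trivial over two disjoint intervals in $\partial F$, and let $\phi$ be an exact symplectomorphism of $U$ with $\phi^{*}\beta=\beta+dh$. Attach
\begin{equation*}
\Sigma\times[-1,1]^{2},\qquad \Theta=\beta+d\big(\chi(x)h\big),
\end{equation*}
over the two intervals, using the identity along $x=-1$ and $\phi$ along $x=1$. Here $x$ is the first coordinate on the square, and $\chi$ equals $0$ near $x=-1$ and $1$ near $x=1$. We get an exact Lefschetz fibration supported in $U$, whose base is $F$ with an oriented band attached.

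Once a Liouville form from the base is added, the two fibers along which we glue are Liouville hypersurfaces in the contact boundary. The piece attached is then the handle of \cite[\S 4.1]{Av} for their Liouville connect sum, with one embedding precomposed by $\phi$. We use the operation in two ways.

\begin{enumerate}
\item An untwisted handle joining two different fibrations forms their boundary sum. The boundary monodromies are composed, as in \cite[\S 8.1]{Av}.
\item Two handles whose four feet are interlaced in a single trivial interval add one to the genus of the base and keep its boundary connected. The boundary now crosses each band once in each direction. Hence, by choosing the two twisting maps, we can multiply the boundary monodromy by any commutator in $\Gamma(U)$.
\end{enumerate}

\begin{prop}\label{Prop:Fibration}
Let $V\subset U$ be an exact Lagrangian sphere, and suppose that $\tau_{V}^{d}$ is a product of commutators in $\Gamma(U)$ for some $d\geq 1$. Then there is an exact Lefschetz fibration $E\rightarrow F$, supported in $U$, with the following properties.
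\begin{enumerate}
\item $F$ and $\partial F$ are connected, and $E$ is trivial over $\partial F$.
\item There is a vanishing path from $\partial F$ to a critical value, whose vanishing cycle is $V$, and near which $E$ is supported in a prescribed neighborhood of $V$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $d$ elementary fibrations for $V$, supported in the prescribed neighborhood, and make each trivial over a boundary interval. Their boundary sum has monodromy $\tau_{V}^{d}$. Reserve part of a trivial interval on the first disk, together with a vanishing path starting there.

The inverse of $\tau_{V}^{d}$ is also a product of commutators. By Lemma \ref{Lemma:Exact}, their entries have exact representatives. Attach one pair of twisted handles for each commutator, away from the reserved interval. The boundary monodromy is now trivial in $\Gamma(U)$. By Section \ref{Sec:Trivializing} we can make the fibration trivial over the whole boundary, without changing it near the chosen path.
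\end{proof}

\section{Closing up Weinstein domains}\label{Sec:Closing}

We begin with surfaces.

\begin{lemma}\label{Lemma:Surface}
Let $(B,\omega_{B})$ be a closed symplectic surface. Let $A\subset B$ be a compact subsurface on which $\omega_{B}$ has a given primitive. If $B\setminus A$ is connected and has positive genus, then $\omega_{B}$ is torus-exact relative to $A$.
\end{lemma}

\begin{proof}
Choose $g:B\rightarrow T^{2}$ of degree one and constant near $A$. Extend the primitive to a $1$-form $\lambda'$ on $B$ with $d\lambda'=\omega_{B}$ near $A$. For a suitable $2$-form $\sigma$ on $T^{2}$, the form $\omega_{B}-d\lambda'-g^{*}\sigma$ has integral zero. It is compactly supported in the connected surface $B\setminus A$, so it has a primitive with compact support there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Retract}]
We argue by induction on the dimension. If $W$ is a surface, let $Z$ be its double with a torus connect summed into the second copy, and extend $d\lambda$ to an area form. Collapsing the torus and folding gives the retraction. Lemma \ref{Lemma:Surface} gives torus-exactness.

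Now let $\dim W=2n+2\geq 4$, and assume the theorem in dimension $2n$.\\

\noindent\textbf{Step 1: Setup.} By Theorem \ref{Thm:BHH}(1), $W$ is homotopic to the total space of some $(\Sigma;V_{1},\dots,V_{k})$ with $\Sigma$ connected. Choose dual disks $D_{i}$ for the $V_{i}$ with disjoint boundaries. For each $i$, choose a compact neighborhood $O_{i}$ of $V_{i}\cup D_{i}$ in $\Sigma$ which strongly deformation retracts onto $V_{i}$. Choose also a closed tubular neighborhood $O_{i}'\subset O_{i}$ of $D_{i}$. It is a ball. These sets may overlap for different $i$.\\

\noindent\textbf{Step 2: Enlarging the fiber.} Take copies $P_{1},\dots,P_{k}$ of the domain of Proposition \ref{Prop:Commutators}. Use Lemma \ref{Lemma:Join} to join $V_{i}$ to the distinguished sphere of $P_{i}$, with handles that meet $\partial\Sigma$ inside $O_{i}'$. Let $R_{i}$ be the union of $P_{i}$ and these two handles. We obtain a connected Weinstein domain
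\begin{equation*}
(\Sigma^{+},\beta),\qquad \Sigma^{+}=\Sigma\cup R_{1}\cup\dots\cup R_{k}.
\end{equation*}
The $R_{i}$ are pairwise disjoint and $R_{i}\cap\Sigma$ lies in the ball $O_{i}'$. So there is a retraction
\begin{equation*}
\rho_{0}:\Sigma^{+}\rightarrow\Sigma\quad\text{with}\quad\rho_{0}(R_{i})\subset O_{i}'.
\end{equation*}

Let $U_{i}$ be the interior of $O_{i}\cup R_{i}$ in $\Sigma^{+}\setminus\partial\Sigma^{+}$. It contains $V_{i}$, $\Int(P_{i})$ and the joining sphere. By Lemma \ref{Lemma:Join} and Proposition \ref{Prop:Commutators}, we have
\begin{equation}\label{Eq:Ui}
\tau_{V_{i}}^{d}\in[\Gamma(U_{i}),\Gamma(U_{i})]\qquad\text{and}\qquad\rho_{0}(U_{i})\subset O_{i}.
\end{equation}

\noindent\textbf{Step 3: Closing the base.} Apply Proposition \ref{Prop:Fibration} to each $V_{i}\subset U_{i}$, with the prescribed neighborhood of $V_{i}$ contained in $\Int(\Sigma)$. We get fibrations $E_{i}\rightarrow F_{i}$ with fiber $\Sigma^{+}$. Choose compact codimension zero submanifolds $N_{i}\subset U_{i}$, containing $V_{i}$, outside of which the $E_{i}$ are products.

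Let $F_{0}$ be a connected surface of positive genus with $k$ boundary circles. Gluing the $E_{i}$ to $(\Sigma^{+}\times F_{0},\beta)$ gives an exact Lefschetz fibration
\begin{equation*}
(E,\Theta)\longrightarrow B=F_{0}\cup F_{1}\cup\dots\cup F_{k}
\end{equation*}
over a closed surface.

Extend the distinguished vanishing paths of the $E_{i}$ by arcs in $F_{0}$ to a common base point. Choose the arcs to be otherwise disjoint and to leave the base point in the order $1,\dots,k$. Let $\Delta\subset B$ be a thin disk neighborhood of the resulting tree. Over $\Delta$ the fibration $E$ is supported in $\Int(\Sigma)$. It therefore contains a subfibration $W'\rightarrow\Delta$ with fiber $\Sigma$ and vanishing cycles $V_{1},\dots,V_{k}$.\\

\noindent\textbf{Step 4: Closing the fiber.} By the inductive hypothesis, $\Sigma^{+}$ lies in a closed connected symplectic manifold $Y$ with a retraction $r_{Y}:Y\rightarrow\Sigma^{+}$, and
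\begin{equation*}
\omega_{Y}=d\beta_{Y}+g_{Y}^{*}\sigma_{Y}.
\end{equation*}
Here $\beta_{Y}$ extends $\beta$, and $g_{Y}$ is a map to a torus which is constant near $\Sigma^{+}$. Since $E$ is a product near the boundaries of its fibers, we can form the closed Lefschetz fibration
\begin{equation*}
\pi:Z=E\cup\big((Y\setminus\Int(\Sigma^{+}))\times B\big)\longrightarrow B.
\end{equation*}
Extend $\Theta$ to $Z$ by $\beta_{Y}$. Regard $g_{Y}$ as a map on $Z$ which is constant on $E$.\\

\noindent\textbf{Step 5: The symplectic form.} Choose an area form $\omega_{B}$ on $B$ and a Liouville primitive for it on $\Delta$. By Lemma \ref{Lemma:Surface}, we can write $\omega_{B}=d\lambda_{B}+g_{B}^{*}\sigma_{B}$, where $\lambda_{B}$ extends this primitive and $g_{B}$ is constant near $\Delta$. By (L3), the form
\begin{equation}\label{Eq:Omega}
\omega=d\big(\Theta+K\pi^{*}\lambda_{B}\big)+g_{Y}^{*}\sigma_{Y}+K(g_{B}\circ\pi)^{*}\sigma_{B}
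\end{equation}
is symplectic for large $K$. The last two terms are pulled back by the map $(g_{Y},g_{B}\circ\pi)$ to a torus, and this map is constant near $W'$.

By (L2), for large $K$ the form $\lambda'=\Theta+K\pi^{*}\lambda_{B}$ makes $W'$, with corners rounded, a Liouville domain homotopic to $W$. Identify their completions and apply the negative Liouville flow. This gives an embedding $\iota:W\rightarrow W'$ which is a homotopy equivalence and satisfies
\begin{equation*}
\iota^{*}\lambda'=c\lambda+dh
\end{equation*}
for some constant $c>0$ and function $h$. Divide $\omega$ by $c$, and change its partial primitive in Equation \eqref{Eq:Omega} by an exact form. Then $\iota$ is symplectic and $\omega$ is torus-exact relative to $(W,\lambda)$.\\

\noindent\textbf{Step 6: The retraction.} Identify $\Sigma$ with the fiber of $W'$ over the base point, and let $L_{i}\subset W'$ be the thimble bounded by $V_{i}$. Consider
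\begin{equation*}
\rho=\rho_{0}\circ r_{Y}:Y\longrightarrow\Sigma\subset W'.
\end{equation*}
By Equation \eqref{Eq:Ui}, $\rho(N_{i})\subset O_{i}$. So we obtain a null-homotopy of $\rho|_{N_{i}}$ in $W'$ by first deforming $O_{i}$ onto $V_{i}$ and then contracting $V_{i}$ across $L_{i}$. Extend it to a homotopy
\begin{equation*}
H_{i}:Y\times[0,1]\rightarrow W'
\end{equation*}
from $\rho$ to a map $\rho_{i}$ which is constant on $N_{i}$.

We define $r:Z\rightarrow W'$ in three pieces.
\begin{enumerate}
\item Over $F_{0}$ we have $Z=Y\times F_{0}$. Away from collars of $\partial F_{0}$, let $r$ equal $\rho$ on each fiber.
\item Over the collar $S^{1}\times[0,1]$ adjacent to $F_{i}$, let $r(y,\theta,s)=H_{i}(y,s)$.
\item Over $F_{i}$, the manifold $Z$ contains $(Y\setminus N_{i})\times F_{i}$. Let $r$ equal $\rho_{i}$ there, and let it take the constant value $\rho_{i}(N_{i})$ on the rest.
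\end{enumerate}
The pieces agree where they meet because $E_{i}$ is trivial over $\partial F_{i}$. Thus $r$ is continuous.

On the base fiber $\Sigma$, the map $r$ is the identity. The thimble $L_{i}$ is swept out by $V_{i}$ as it moves along the $i$th path. While the path crosses the collar, $r$ performs the contraction of $V_{i}$ across $L_{i}$. Before that it fixes $V_{i}$, and afterwards it is constant. Hence $r|_{L_{i}}$ is homotopic to the inclusion relative to $V_{i}$. As $W'$ deformation retracts onto $\Sigma\cup L_{1}\cup\dots\cup L_{k}$, the map $r|_{W'}$ is homotopic to the identity.

Composing $r$ with a homotopy inverse of $\iota$ gives a map $Z\rightarrow W$ whose restriction to $W$ is homotopic to the identity. By the homotopy extension property, it is homotopic to a retraction.
\end{proof}

\section{Caps for arbitrary contact manifolds}\label{Sec:Caps}

Throughout this section $n\geq 2$. We reduce Theorem \ref{Thm:Caps} to Theorem \ref{Thm:Retract} by cutting a null-bordism in the middle and turning one half over. This is in the spirit of the folded decompositions of \cite{Ba, Br}, and of the arguments in \cite{BCS, La}.

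\subsection{From stable to unstable complex structures}

The following lemma is standard; compare \cite[\S 2]{BCS}.

\begin{lemma}\label{Lemma:Unstable}
Let $N$ be a compact connected stably complex manifold whose boundary is $\Mxi$, with its natural stable complex structure. After interior connected sums with copies of $S^{2}\times S^{2n}$ or $S^{1}\times S^{2n+1}$, the manifold $N$ has an almost complex structure inducing the almost contact structure of $\xi$.
\end{lemma}

\begin{proof}
For dimensional reasons, the complex bundle $TN\oplus\R^{2l}$ splits as $\eta\oplus\C^{l}$, extending the splitting $(\xi\oplus\C)\oplus\C^{l}$ along $M$. We now have two $2l$-frames in the same real bundle, and they agree along $M$. The only obstruction to a homotopy between them relative to $M$ lies in
\begin{equation*}
H^{2n+2}\big(N,M;\pi_{2n+2}(V_{2l}(\R^{2n+2l+2}))\big)\cong\Z.
\end{equation*}
Up to sign, it is half the difference of the Euler numbers of $TN$ and $\eta$, taken relative to the outward normal.

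A connected sum with the stably framed manifold $S^{2}\times S^{2n}$ or $S^{1}\times S^{2n+1}$ changes the Euler number of $TN$ by $2$ or $-2$. It leaves the top Chern number of $\eta$ unchanged. So we can make the obstruction vanish, and then $TN\cong\eta$ relative to $M$.
\end{proof}

\subsection{Folding a null-bordism}

\begin{prop}\label{Prop:Fold}
Let $(N,J)$ be a compact connected almost complex manifold with $\partial N=M$, such that $J$ induces the almost contact structure of $\xi$. Then there exist
\begin{enumerate}
\item a connected Weinstein domain $W_{0}$,
\item a connected Weinstein cobordism $W_{1}$ with concave end $\Mxi$ and convex end $\partial W_{0}$, and
\item maps $W_{0}\rightarrow N$ and $W_{1}\rightarrow N$ which agree on $\partial W_{0}$, the second being the identity on $M$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a handle decomposition of $N$, ordered by index, with one $0$-handle and no handle of top index. Write
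\begin{equation*}
N=N_{-}\cup_{Y}N_{+},
\end{equation*}
where $N_{-}$ contains all handles of index less than $n+1$ and $N_{+}$ contains all handles of index greater than $n+1$. The $(n+1)$-handles may be divided between them as we please. The manifolds $N_{-}$, $Y$ and $N_{+}$ are connected.

We can arrange that $\chi(N_{+},Y)=0$. Indeed, introduce a canceling pair of handles of indices $(n,n+1)$ or $(n+1,n+2)$, and assign the first handle to $N_{-}$ and the second to $N_{+}$. The two choices change $\chi(N_{+},Y)$ by $1$ and $-1$, in some order.

It follows that $N_{+}$ has a nowhere vanishing vector field $v$ pointing inward along $Y$ and outward along $M$. Choose a Hermitian metric for which $v$ is normal to the boundary. Let $J'$ equal $-J$ on the complex line spanned by $v$, and equal $J$ on its orthogonal complement. Regard $(N_{+},J')$ as a cobordism from $M$ to $Y$, traversed in the direction $-v$. Since $J'(-v)=Jv$, the structures $J$ and $J'$ induce the same almost contact structures on both $M$ and $Y$. Viewed from $M$, all handles of $N_{+}$ have index at most $n+1$.

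By Theorem \ref{Thm:Eliashberg}, $N_{-}$ is a Weinstein filling of some $(Y,\xi_{1})$, and $N_{+}$ is a Weinstein cobordism from $\Mxi$ to some $(Y,\xi_{2})$. Moreover, $\xi_{1}$ and $\xi_{2}$ are homotopic as almost contact structures. With $T_{1},T_{2}$ as in Theorem \ref{Thm:Lazarev}(1), set
\begin{equation*}
W_{0}=N_{-}\cup T_{1},\qquad W_{1}=N_{+}\cup T_{2}.
\end{equation*}
Both map to $N$ by collapsing $T_{i}$ onto $Y$. The contactomorphism between their convex ends is homotopic to the identity of $Y$. So the two maps are homotopic there, and we can make them agree by a change in a collar.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Caps}]
We have already seen that the condition is necessary. Conversely, suppose that $f$ extends over a stably complex null-bordism $N$ of $\Mxi$. Since $X$ is path connected, we may assume that $N$ is connected. The map also extends over the connected sums of Lemma \ref{Lemma:Unstable}, by collapsing the new summands. So we may assume that $N$ is almost complex.

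Take $W_{0}$ and $W_{1}$ from Proposition \ref{Prop:Fold}. Embed $W_{0}$ in a closed manifold $Z$ with a retraction $r$, as in Theorem \ref{Thm:Retract}. Scale down the Liouville form of $W_{1}$, and extend $W_{1}$ by a piece of symplectization so that the contact forms on $\partial W_{0}$ match. Then
\begin{equation*}
C=W_{1}\cup\big(Z\setminus\Int(W_{0})\big)
\end{equation*}
is a connected cap of $\Mxi$. It is torus-exact because $W_{1}$ is exact and the form on $Z$ is torus-exact relative to $W_{0}$.

Map $C$ to $N$ by the given map on $W_{1}$, and by the composition of $r$ with $W_{0}\rightarrow N$ on the rest. These agree on $\partial W_{0}$. Composing with $N\rightarrow X$ extends $f$ over $C$.
\end{proof}

\section{Applications of Theorem \ref{Thm:Caps}}\label{Sec:Applications}

\subsection{Weak fillings}

The gluing argument below is the usual deformation of a weak collar. Compare \cite{MNW} and \cite[\S 4.3]{Av}.

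\begin{proof}[Proof of Theorem \ref{Thm:Weak}]
Write $\Omega=\omega|_{TM}$. Suppose first that $(C,\omega_{C})$ is a cap of $\Mxi$ over which $[\Omega]$ extends. On a collar $[1,1+\epsilon)\times M$ of $\partial C$ we have $\omega_{C}=d(s\alpha)$ for some contact form $\alpha$. Choose a closed $2$-form $\eta$ on $C$ which equals the pullback of $\Omega$ on this collar.

By Definition \ref{Def:Weak}, the form $\Omega+d(t\alpha)$ is symplectic on $(-\delta,\infty)\times M$ for small $\delta>0$. By the neighborhood theorem for hypersurfaces, we may identify a collar of $M$ in $W$ with $(-\delta,0]\times M$ carrying this form. For large $K$, the form $K\omega_{C}+\eta$ is symplectic on $C$. On the collar of $C$ it equals $\Omega+d(t\alpha)$ with $t=Ks$. Therefore the three forms
\begin{equation*}
\omega,\qquad\Omega+d(t\alpha),\qquad K\omega_{C}+\eta
\end{equation*}
fit together to give a symplectic form $\omega_{Z}$ on
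\begin{equation*}
Z=W\cup\big([0,K]\times M\big)\cup C.
\end{equation*}
It remains to choose the cap.

(1) Choose integral classes spanning $H^{2}(M;\R)$, and let $f:M\rightarrow X=(\C P^{\infty})^{b}$ classify them. Both $\Omega^{U}_{*}$ and $H_{*}(X;\Z)$ vanish in odd degrees, so $\Omega^{U}_{2n+1}(X)=0$. Theorem \ref{Thm:Caps} gives a cap over which every class in $H^{2}(M;\R)$ extends.

(2) Choose an $\omega$-compatible almost complex structure on $W$ which preserves $\xi$. The forms $\omega|_{\xi}$ and $d\alpha|_{\xi}$ are homotopic through non-degenerate forms, so $W$ is a stably complex null-bordism of $\Mxi$. Apply Theorem \ref{Thm:Caps} with $X=W$ and $f$ the inclusion. We get a connected torus-exact cap $C$ and a map $F:C\rightarrow W$. We may take $F$ to be smooth and equal to the projection to $M$ on the collar. Put $\eta=F^{*}\omega$.

The identity of $W$, the projection of the neck to $M$, and $F$ define a retraction $r:Z\rightarrow W$. Write $\omega_{C}=d\lambda_{C}+g^{*}\sigma$ as in Definition \ref{Def:TorusExact}, and extend $g$ by a constant to $Z$. The form $K\lambda_{C}$ continues as $t\alpha$ over the neck, and can be cut off in the collar of $W$. Hence
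\begin{equation*}
[\omega_{Z}]=r^{*}[\omega]+K\,g^{*}[\sigma].
\end{equation*}
If $\omega$ vanishes on $\pi_{2}(W)$, then both terms vanish on $\pi_{2}(Z)$.
\end{proof}

Corollary \ref{Cor:Semifilling} follows by applying part (1) to the unwanted boundary components.

\subsection{Symplectic domination}

\begin{proof}[Proof of Theorem \ref{Thm:Steenrod}]
The implications $(3)\Rightarrow(2)\Rightarrow(1)$ are clear. Suppose that $x$ is carried by a closed stably complex manifold $N'$, which we may take to be connected. Fix an orientation preserving embedding $\disk^{2n+2}\subset N'$. Let $N$ be the closure of the complement of this ball, with the opposite stable complex structure. Then $N$ is a stably complex null-bordism of the standard contact sphere $\partial\disk^{2n+2}$.

By Theorem \ref{Thm:Caps}, the inclusion $\partial\disk^{2n+2}\rightarrow N$ extends over a connected torus-exact cap $C$. Gluing a suitably scaled standard ball to $C$ gives a closed, connected, symplectically aspherical manifold $Z$. Map $Z$ to $N'$ by the identity on the ball and by the extension on $C$. Each interior point of the ball has exactly one preimage, so this map has degree one. Thus $Z$ carries $x$.
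\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Domination}]
The image of $\Omega^{U}_{m}(X)\rightarrow H_{m}(X;\Z)$ contains all multiples of a positive integer which depends only on $m$ \cite{Bu}. It is everything if $H_{*}(X;\Z)$ is torsion-free \cite{CS}. It contains $[X]$ if $X$ is stably complex. Now apply Theorem \ref{Thm:Steenrod}.
\end{proof}

\begin{rmk}\label{Rmk:Spinc}
Suppose that $f:Z\rightarrow X$ has degree one and $Z$ is almost complex. Naturality of $Sq^{2}$ and Wu's formula show that $w_{2}(X)$ is the reduction of the integral class $f_{!}c_{1}(Z)$. So a manifold which is not $\mathrm{spin}^{c}$, such as $(SU(3)/SO(3))\times S^{1}$, receives no degree one map from a symplectic manifold.
\end{rmk}

\subsection{Weakly exact Lagrangians}

\begin{proof}[Proof of Corollary \ref{Cor:Lagrangian}]
Apply Theorem \ref{Thm:Retract} to a Weinstein structure on $\disk^{*}Q$ for which the zero section is Lagrangian. Composing with the bundle projection, we obtain a retraction $Z\rightarrow Q$. The boundary of any disk in $(Z,Q)$ is therefore contractible in $Q$. Capping it inside the Lagrangian $Q$ gives a sphere with the same area, and this area is zero because $\omega$ is torus-exact.
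\end{proof}

\end{document}
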